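\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Gauss sums and Jacobians of prescribed dimension and rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q$ be a prime power which is odd or a square.
For all $g\ge1$ and $r\ge0$, we construct infinitely many absolutely
simple, non-isotrivial Jacobians of dimension $g$ over $\F_q(t)$
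whose Mordell--Weil rank is exactly $r$.
They satisfy the conjecture of Birch and Swinnerton-Dyer.
\end{abstract}

\section{Introduction}

We fix a finite field $\F_q$ of characteristic $p$ and an algebraic
closure $\F$ of it. Let $\sigma\colon\F\to\F;\ x\mapsto x^q$.
Let $K:=\F_q(t)$, with algebraic closure $\overline K$.
For an abelian variety $J$ over $K$, the group $J(K)$ is finitely
generated. We write the $L$-function of $J$ as $L(J,T)$ with
$T=q^{-s}$. We say that $J$ satisfies the BSD conjecture if
\[
\rank J(K)=\ord_{T=q^{-1}}L(J,T).
\]
By \cite{KT}, this equality implies the finiteness of the
Tate--Shafarevich group and the formula for the leading term.

We consider the following problem. For which pairs $(g,r)$ is there an
absolutely simple abelian variety of dimension $g$ and rank $r$ over a
given global field, and are there infinitely many?
Over any number field, there are infinitely many elliptic curves of
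rank $r$ for $0\le r\le4$ (\cite{KP}, \cite{Zy}).
Hyperelliptic curves of prescribed genus and rank are studied in
\cite{GP} over number fields and in \cite{CIMP} over $\Q(t)$.

Over $K$, the ranks of elliptic curves are unbounded by
Tate--Shafarevich \cite{TS} and Ulmer \cite{U1}.
In \cite{U2}, Ulmer proved that, for all $g$ and $r$, there is an
absolutely simple, non-isotrivial Jacobian of dimension $g$ over
$\F_p(t)$ of rank \emph{at least} $r$.
Pries and Ulmer \cite{PU} obtained similar lower bounds for
hyperelliptic curves over Artin--Schreier extensions, and computed
the exact ranks in some special families.
For $g=1$, Griffon \cite{G2} obtained every odd rank over $\F_p(t)$
under a hypothesis related to Artin's conjecture on primitive roots.

In this paper, we show that every pair $(g,r)$ occurs over $K$ if $q$
is odd or a square. Our curves are of the type studied in \cite{PU},
and their $L$-functions are products indexed by the $\sigma$-orbits in
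a finite $\F_p$-vector space. We choose the curves so that each factor
has only one reciprocal root of the $p$-adic valuation needed for a
central zero. We evaluate this root by a quadratic Gauss sum.
The rank is then given by the number of orbits, independently of $g$,
and this number can be prescribed by linear algebra.

We now introduce the curves. Let $V\subset\F$ be a finite
$\sigma$-stable $\F_p$-subspace of dimension $k$.
We define additive polynomials over $\F_q$ by
\[
B(x):=\prod_{b\in V}(x-b)=\sum_{i=0}^k\beta_ix^{p^i},\qquad
A(t):=\sum_{i=0}^k\beta_i^{p^{-i}}t^{p^{k-i}}.
\]
Then $\deg A=p^k$ and $A'=1$. Let $\mathcal O_V$ be a set of
representatives of the $\sigma$-orbits in $V\setminus\{0\}$, and let
$d_b:=[\F_q(b):\F_q]$.

Assume that $p$ is odd. Let $P\in\F_q[x]$ be monic and squarefree of
degree $g\ge1$. Let $N\in\F_q[x]$ be prime to $P$, of degree $g+2$,
with leading coefficient $c$. Let $X_V$ be the smooth projective curve
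of genus $g$ over $K$ defined by
\begin{equation}\label{curve}
w^2=P(x)\bigl(N(x)+A(t)P(x)\bigr),
\end{equation}
and let $J_V$ be its Jacobian. We put $\epsilon(c):=1$ if $c$ is a
square in $\F_q$, and $\epsilon(c):=0$ otherwise.

\begin{theorem}\label{formula}
Assume that $p$ is odd. Then $J_V$ satisfies the BSD conjecture, and
there are algebraic numbers $\tau_b$ for $b\in\mathcal O_V$ such that
\[
\rank J_V(K)=\epsilon(c)+|\{b\in\mathcal O_V\mid\tau_b=1\}|.
\]
They have the following properties.
\begin{itemize}
\item[{\rm(1)}] If $-b$ lies in the $\sigma$-orbit of $b$, then
$\tau_b=1$.
\item[{\rm(2)}] If $d_b$ is odd and $\epsilon(c)=0$, then
$\tau_b\ne1$.
\end{itemize}
\end{theorem}

A central zero attached to an orbit as in (1) is an instance of a
phenomenon found by Ulmer (\cite[Theorem 4.5]{U2},
\cite[\S2]{PU}). The point here is that there are no further zeros.
By choosing $V$, $P$ and $N$ suitably, we obtain our main result.

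\begin{theorem}\label{main}
Assume that $q$ is odd or a square. Let $g\ge1$ and $r\ge0$.
There are infinitely many double covers of $\mathbb P^1_K$ of genus
$g$ whose Jacobians $J$ are pairwise non-isogenous over $\overline K$
and have the following properties.
\begin{itemize}
\item[{\rm(1)}] We have $\rank J(K)=r$.
\item[{\rm(2)}] We have $\End(J_{\overline K})=\Z$, and
$J_{\overline K}$ is not isogenous to an abelian variety defined over
$\F$.
\item[{\rm(3)}] The BSD conjecture holds for $J$.
\end{itemize}
\end{theorem}

The case where $q$ is an even square is proved in Appendix \ref{two}
with another family of curves. In Corollary \ref{higher}, we extend
(1) and (2) to finitely generated fields of transcendence degree at
least two. We do not treat the case where $q$ is an odd power of $2$,
nor function fields of curves of positive genus.

\section{The curves $X_V$}

For a finite field $\F_Q$ of characteristic $p$, let
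\[
\psi_Q(x):=\exp\bigl(2\pi\sqrt{-1}\,\Tr_{\F_Q/\F_p}(x)/p\bigr).
\]
The first two lemmas hold for every $p$.

\begin{lemma}\label{count}
Let $Q$ be a power of $q$. For $u\in\F_Q$, we have
\[
|\{t\in\F_Q\mid A(t)=u\}|=\sum_{b\in V\cap\F_Q}\psi_Q(-bu).
\]
\end{lemma}
\begin{proof}
The left hand side is $Q^{-1}\sum_{b,t\in\F_Q}\psi_Q(bA(t)-bu)$.
Raising the $i$-th term of $bA(t)$ to the power $p^i$, we obtain
$\psi_Q(bA(t))=\psi_Q(B(b)t^{p^k})$. The sum of this over $t$ is $Q$
if $b\in V$ and $0$ otherwise.
\end{proof}

\begin{lemma}\label{orbits}
\begin{itemize}
\item[{\rm(1)}] Let $m\ge1$ be prime to $p$, and let $k$ be the order
of $p$ modulo $m$. There is a $\sigma$-stable subspace $V_m\subset\F$
of dimension $k$ such that every orbit in $V_m\setminus\{0\}$ has $m$
elements. If $m$ is even, then $\sigma^{m/2}=-1$ on $V_m$.
\item[{\rm(2)}] Let $s\ge1$ be prime to $p$. There are infinitely many
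$m$ such that $|\mathcal O_{V_m}|=s$. If $p$ is odd, they can be taken
to be even.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Let $\alpha\in\F^\times$ have order $m$, so that
$\F_p(\alpha)=\F_{p^k}$. The $\F_p$-span of a normal basis of
$\F_{q^m}/\F_q$ is isomorphic to $\F_p[T]/(T^m-1)$, with $\sigma$
acting as $T$. Since $p\nmid m$, it has a direct summand $V_m$
isomorphic to $\F_p(\alpha)$, with $\sigma$ acting as multiplication
by $\alpha$. This subspace has the required properties.

(2) Take $k$ such that $s\mid p^k-1$, and such that $2s\mid p^k-1$ if
$p$ is odd. Let $m:=(p^k-1)/s$. If $k$ is large, then $m\ge p^{k/2}$,
and hence the order of $p$ modulo $m$ is $k$. The number of orbits is
then $(p^k-1)/m=s$.
\end{proof}

We recall a criterion for the BSD conjecture. It combines Tate's
theorem for products of curves with the equivalence between the Tate
conjecture for a fibred surface and the BSD conjecture for its generic
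fibre.

\begin{theorem}[{\cite[Chapters 6 and 8]{U3}}]\label{dpc}
Let $X$ be a smooth projective geometrically connected curve of
positive genus over $K$. Assume that a surface over $\F_q$ with
function field $K(X)$ admits a dominant rational map from a product of
two curves. Then the Jacobian of $X$ satisfies the BSD conjecture.
\end{theorem}

In the rest of this section and in \S\S\ref{det}--\ref{half}, we
assume that $p$ is odd. Let $\chi_Q$ be the quadratic character of
$\F_Q$, with $\chi_Q(0)=0$. Let
\[
f:=N/P,\qquad U:=\mathbb A^1_{\F_q}\setminus\{P=0\}.
\]
The function $f$ has a double pole at $\infty$ and $g$ simple poles.
The next proof is that of \cite[\S3]{PU}, which adapts a construction
of Berger \cite{Be}.

\begin{lemma}\label{bsd}
The Jacobian $J_V$ satisfies the BSD conjecture.
\end{lemma}
\begin{proof}
Consider the curves $A(z_1)=y^2$ and $A(z_2)=f(x)$. They are totally
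ramified over $y=\infty$ and $x=\infty$, respectively, and hence
geometrically irreducible. The equations $w=P(x)y$ and $t=z_1-z_2$
define a dominant map from their product to the surface \eqref{curve}.
Thus Theorem \ref{dpc} applies.
\end{proof}

Let $H:=H^1(X_{V,\overline K},\Q_2)$. For a power $Q$ of $q$ and
$u\in\F_Q$, let
\begin{equation}\label{trace}
a_Q(u):=-\chi_Q(c)-\sum_{x\in U(\F_Q)}\chi_Q(f(x)+u).
\end{equation}

\begin{lemma}\label{local}
\begin{itemize}
\item[{\rm(1)}] For $t_0\in\F_Q$, the trace of the geometric Frobenius
over $\F_Q$ on the inertia invariants of $H$ at $t_0$ is
$a_Q(A(t_0))$.
\item[{\rm(2)}] The space of inertia invariants of $H$ at $\infty$ is
zero.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\tilde P(x,z)$ and $\tilde N(x,z)$ be the homogenizations of $P$
and $N$. Let $\mathcal X\to\mathbb A^1$ be the family of double covers
of $\mathbb P^1$ defined by
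$w^2=\tilde P(\tilde N+A(t)z^2\tilde P)$.

(1) The derivative of the right hand side of \eqref{curve} with
respect to $t$ is $P^2$. At a root of $P$, its derivative with respect
to $x$ is $P'N\ne0$. Over $(x:z)=(1:0)$, we have $w^2=c\ne0$.
Hence $\mathcal X$ is regular. Its fibres are geometrically integral,
because each root of $P$ is a simple root of the right hand side.
Thus $\mathrm{Pic}^0_{\mathcal X/\mathbb A^1}$ is the N\'eron model of
$J_V$ (\cite[9.5, Theorem 1]{BLR}), and the inertia invariants at
$t_0$ form the first cohomology group of the geometric fibre.
The trace is therefore
$Q+1-|\mathcal X_{t_0}(\F_Q)|=a_Q(A(t_0))$.

(2) The twist of $X_V$ by $K(\sqrt{A})/K$ is defined by
$w^2=\tilde P(z^2\tilde P+A^{-1}\tilde N)$. Its reduction at
$t=\infty$ is the nodal curve $w^2=(z\tilde P)^2$. Hence inertia acts
unipotently on its cohomology. Since $\deg A$ is odd,
$K(\sqrt A)/K$ is ramified at $\infty$. Thus some element of the
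inertia group has $-1$ as its only eigenvalue on $H$.
\end{proof}

Let $b\in\F^\times$ and $Q:=q^{d_b}$. For $a\in\F_Q^\times$, we
consider the Gauss sum
\[
\gamma_Q(a):=-\sum_{y\in\F_Q}\psi_Q(ay^2)
=-\sum_{v\in\F_Q}\chi_Q(v)\psi_Q(av).
\]
We have
\begin{equation}\label{gauss}
\gamma_Q(a)=\chi_Q(a)\gamma_Q(1),\qquad \gamma_Q(1)^2=\chi_Q(-1)Q.
\end{equation}
Let
\[
L_b(T):=\exp\Bigl(\sum_{n\ge1}\frac{T^n}{n}
\sum_{x\in U(\F_{Q^n})}\psi_{Q^n}(bf(x))\Bigr).
\]
This is the $L$-function of an Artin--Schreier character of $\F_Q(x)$
whose conductor has degree $2g+3$. By Weil's theorem
(cf.\ \cite{Bo}), we can write
\[
L_b(T)=\prod_{i=0}^{2g}(1-\lambda_iT)
\]
with algebraic integers $\lambda_i$ of absolute value $Q^{1/2}$.
Since $f\in\F_q(x)$, we have $L_{\sigma(b)}=L_b$.

A computation similar to the following is found in \cite{G1}.

\begin{proposition}\label{L}
We have
\[
L(J_V,T)=(1-\chi_q(c)qT)\prod_{b\in\mathcal O_V}
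L_b\bigl(\gamma_{q^{d_b}}(-b)\,T^{d_b}\bigr).
\]
\end{proposition}
\begin{proof}
By Lemma \ref{local}, we have $\log L(J_V,T)=\sum_{n\ge1}S_nT^n/n$,
where $S_n=\sum_{t\in\F_{q^n}}a_{q^n}(A(t))$. We apply Lemma
\ref{count} and substitute $v=f(x)+u$. The term for $b=0$ vanishes,
and we obtain
\[
S_n=-(\chi_q(c)q)^n-\sum_{\substack{b\in V\cap\F_{q^n}\\ b\ne0}}\
\sum_{v\in\F_{q^n}}\chi_{q^n}(v)\psi_{q^n}(-bv)
\sum_{x\in U(\F_{q^n})}\psi_{q^n}(bf(x)).
\]
The orbit of $b$ occurs if and only if $d_b\mid n$. By the
Hasse--Davenport relation, it then contributes
$-d_b\sum_i(\gamma_{q^{d_b}}(-b)\lambda_i)^{n/d_b}$ to $S_n$.
This gives the formula.
\end{proof}

We now choose $P$ and $N$ so that $J_V$ is absolutely simple.
Let $P$ be the minimal polynomial of an element of a normal basis of
$\F_{q^g}/\F_q$. The sum of its roots is non-zero. Hence $P$ and
$R(x):=(-1)^gP(-x)$ are distinct monic irreducible polynomials, both
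different from $x$. For any $c\in\F_q^\times$, we put
\begin{equation}\label{choice}
N(x):=cx^2R(x).
\end{equation}

\begin{lemma}\label{galois}
Assume \eqref{choice}. The Galois group of $N(x)+uP(x)$ over $\F(u)$
is the symmetric group $S_{g+2}$.
\end{lemma}
\begin{proof}
The inertia group at $u=\infty$ is generated by a transposition.
A primitive group containing a transposition is the full symmetric
group, and so is a normal subgroup of $S_{g+2}$ containing one.
Hence it suffices to show that the Galois group over $\F_q(u)$ is
primitive.

Suppose that it is not. By L\"uroth's theorem, $f=f_1\circ f_2$ with
$f_1,f_2\in\F_q(x)$ of degree greater than one. We may assume that
$f_2(\infty)=\infty$. Then $f_1(\infty)=\infty$, and every pole of
$f_2$ is one of the two places $\infty$ and $(P)$. If $(P)$ is a pole
of $f_2$, then $\infty$ is the only pole of $f_1$ and is simple.
This contradicts $\deg f_1>1$. Hence $f_2$ is a polynomial, and its
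degree is two. Thus $f(a-x)=f(x)$ for some $a\in\F_q$. Since $0$ is
the only double zero of $f$, we have $a=0$. This contradicts $P\ne R$.
\end{proof}

\begin{proposition}\label{end}
Assume \eqref{choice}. Then $\End(J_{V,\overline K})=\Z$, and $J_V$
does not have potentially good reduction at any root of $A$.
\end{proposition}
\begin{proof}
The curve $X_V$ is the pull-back of $X_{\{0\}}$ by $A$. Hence we may
assume that $V=\{0\}$, and we write $u$ for $t=A(t)$. Let $G$ be the
image of the absolute Galois group of $\F(u)$ in $\mathrm{Sp}(H)$.

We first show that $H$ is irreducible under $G$. The sum
$\sum_{u\in\F_Q}\chi_Q((u+a)(u+a'))$ is $Q-1$ if $a=a'$ and $-1$
otherwise. Hence \eqref{trace} gives
\[
\sum_{u\in\F_Q}a_Q(u)^2
=Q+Q\,|\{(x,x')\in U(\F_Q)^2\mid f(x)=f(x')\}|-|U(\F_Q)|^2.
\]
By Lemma \ref{galois}, the curve $f(x)=f(x')$ is the union of the
diagonal and one other geometrically irreducible curve. Thus the sum
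is $Q^2+O(Q^{3/2})$ as $Q$ runs through the powers of $q$. The points
of bad reduction contribute $O(Q)$. A lisse sheaf on a curve which is
pure of weight one and has this second moment is geometrically
irreducible (\cite[Lemma 7.0.3]{K2}).

The fibre $w^2=cx^2PR$ of $\mathcal X$ at $u=0$ is integral, and its
only singularity is a node. Let $\theta\in G$ be the image of an
element of the inertia group at $0$ which generates its tame quotient.
By the Picard--Lefschetz formula, $\theta$ is a non-trivial symplectic
transvection. It has infinite order, which proves the second
assertion.

Fix a root $a$ of $P$. The pairs $\{a,x_i\}$, where $x_i$ runs through
the roots of $N+uP$, define distinct points of $J_V[2]$. Hence the
Galois action on these roots factors through $G$, and we obtain a
surjection $G\to S_{g+2}$. Since $f$ has one double zero and $g$
simple zeros, $\theta$ maps to a transposition.

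Let $\Theta$ be the conjugacy class of $\theta$ in $G$. For
$\eta\in\Theta$, let $D_\eta$ be the line $(\eta-1)H$. We join two
elements of $\Theta$ by an edge if their images in $S_{g+2}$ do not
commute. This graph is connected, because $\Theta$ maps onto the set
of transpositions and $g+2\ge3$. If $\eta$ and $\eta'$ are joined,
then $D_\eta$ and $D_{\eta'}$ are not orthogonal, and hence $\eta-1$
maps $D_{\eta'}$ onto $D_\eta$.

Let $\varphi\in\End(J_{V,\overline K})$. It commutes with a positive
power $\eta^n=1+n(\eta-1)$ of each $\eta\in\Theta$, and hence with
$\eta-1$. Thus it acts on each $D_\eta$ by a scalar. This scalar is
the same for joined elements, and so is independent of $\eta$.
The lines $D_\eta$ span $H$ by irreducibility. Hence $\varphi$ is a
scalar on $H$. Since $\End(J_{V,\overline K})\otimes\Q_2$ acts
faithfully on $H$, the first assertion follows.
\end{proof}

\section{Evaluation of $\tau_b$}

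\subsection{The leading coefficient of $L_b$}\label{det}

We return to arbitrary $P$ and $N$. We fix $b\in\F^\times$, and write
$Q:=q^{d_b}$ and $\gamma:=\gamma_Q$.

The following is an instance of the product formula for epsilon
factors (\cite{La}); compare \cite[\S3]{TT} for characters ramified at
one point with Swan conductor two. We prove it directly by the method
of stationary phase.

\begin{proposition}\label{product}
There is a $p$-th root of unity $\zeta$ such that
\[
\lambda_0\lambda_1\cdots\lambda_{2g}=\zeta\,Q^g\gamma(bc).
\]
\end{proposition}
\begin{proof}
For a monic polynomial $D\in\F_Q[x]$ prime to $P$, let
$f(D)\in\F_Q$ be the sum of the values of $f$ at the roots of $D$,
counted with multiplicity. Expanding the Euler product of $L_b$ and
taking the coefficient of $T^{2g+1}$, we have
\begin{equation}\label{top}
-\lambda_0\cdots\lambda_{2g}=\sum_{\deg D=2g+1}\psi_Q(bf(D)).
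\end{equation}
Each such $D$ is written uniquely as
\[
D=(x+s)P^2+D_1P+D_0,
\]
where $s\in\F_Q$, the polynomials $D_0,D_1\in\F_Q[x]$ have degree less
than $g$, and $D_0$ is prime to $P$.

Let $a$ run through the roots of $P$. We write
\[
f(x)=cx^2+c_1x+c_0+\sum_a\frac{N(a)}{P'(a)}\cdot\frac1{x-a}.
\]
By Lagrange interpolation, the coefficient of $x^{g-1}$ in $D_1$ is
$\delta:=\sum_aD_1(a)/P'(a)$. The polynomial $D$ differs from
$(x+s)P^2+\delta x^{2g-1}$ only in degrees at most $2g-2$. Hence, with
$\xi$ running through the roots of $D$, we have
\begin{gather*}
\sum_\xi\xi=-s+2\sum_aa,\qquad
\sum_\xi\xi^2=s^2+2\sum_aa^2-2\delta,\\
\sum_\xi\frac1{\xi-a}=-\frac{D'(a)}{D(a)}
=-\frac{P'(a)D_1(a)+D_0'(a)}{D_0(a)}.
\end{gather*}
It follows that
\[
f(D)=cs^2-c_1s+\kappa(D_0)
-\sum_a\Bigl(\frac{2c}{P'(a)}+\frac{N(a)}{D_0(a)}\Bigr)D_1(a),
\]
where $\kappa(D_0)\in\F_Q$ does not depend on $s$ or $D_1$.

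The last sum is an $\F_Q$-linear form in $D_1$. It is identically zero
if and only if $D_0\equiv-NP'/(2c)\pmod P$. This determines one
polynomial $D_0$, which is prime to $P$. The sum over $D_1$ in
\eqref{top} gives a factor $Q^g$ for this $D_0$ and vanishes for all
the others. Completing the square in $s$, we find that the right hand
side of \eqref{top} is
\[
-Q^g\gamma(bc)\,\psi_Q\Bigl(b\kappa(D_0)-\frac{bc_1^2}{4c}\Bigr).
\qedhere
\]
\end{proof}

\subsection{The reciprocal root of slope $1/2$}\label{half}

We fix a prime $\mathfrak p$ of $\overline\Q\subset\mathbb C$ over
$p$. Let $v$ be its valuation, normalized by $v(Q)=1$.

\begin{lemma}\label{slopes}
After renumbering, we have
\[
v(\lambda_0)=\tfrac12,\qquad v(\lambda_i)=0,\qquad
v(\lambda_{g+i})=1\qquad(1\le i\le g).
\]
Moreover, $\lambda_0/\gamma(bc)\equiv1\pmod{\mathfrak p}$.
\end{lemma}
\begin{proof}
The values of $\psi_Q$ are congruent to $1$ modulo $\mathfrak p$.
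Hence the Euler products of $L_b$ and $L_{-b}$ are both congruent to
that of the zeta function of $U_{\F_Q}$. Thus
\begin{equation}\label{cong}
L_{\pm b}(T)\equiv\frac{\prod_\pi(1-T^{\deg\pi})}{1-QT}
\equiv\prod_\pi(1-T^{\deg\pi})\pmod{\mathfrak p},
\end{equation}
where $\pi$ runs through the irreducible factors of $P$ over $\F_Q$.
The last polynomial has degree $g$. Hence exactly $g$ of the
$\lambda_i$ are units, say $\lambda_1,\dots,\lambda_g$.

The polynomial $L_{-b}$ is the complex conjugate of $L_b$, and so its
reciprocal roots are the $Q/\lambda_i$. Exactly $g$ of these are
units, say $Q/\lambda_{g+1},\dots,Q/\lambda_{2g}$. By \eqref{cong},
their product is congruent to $\lambda_1\cdots\lambda_g$.
Proposition \ref{product} now gives
\[
\frac{\lambda_0}{\gamma(bc)}
=\zeta\prod_{i=1}^g\frac{Q/\lambda_{g+i}}{\lambda_i}
\equiv1\pmod{\mathfrak p}.
\]
Finally, $v(\gamma(bc))=1/2$ by \eqref{gauss}.
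\end{proof}

We define
\[
\tau_b:=\gamma(-b)\lambda_0/Q.
\]

\begin{corollary}\label{tau}
\begin{itemize}
\item[{\rm(1)}] The order of $L_b(\gamma(-b)T^{d_b})$ at $T=q^{-1}$ is
$1$ if $\tau_b=1$ and $0$ otherwise.
\item[{\rm(2)}] We have
$\tau_b\equiv\chi_q(c)^{d_b}\pmod{\mathfrak p}$.
\item[{\rm(3)}] If $-b$ lies in the $\sigma$-orbit of $b$, then
$\tau_b=1$.
\end{itemize}
\end{corollary}
\begin{proof}
(1) For $i\ge1$, the valuation of $\gamma(-b)\lambda_i$ is $1/2$ or
$3/2$. Hence $\gamma(-b)\lambda_i\ne Q$. The remaining factor is
$1-\tau_b(qT)^{d_b}$.

(2) By \eqref{gauss}, we have
$\gamma(-b)\gamma(bc)=\chi_Q(c)Q=\chi_q(c)^{d_b}Q$. We apply Lemma
\ref{slopes}.

(3) In this case $L_{-b}=L_b$. Thus $Q/\lambda_0$ is a reciprocal root
of $L_b$ of valuation $1/2$, and so $\lambda_0^2=Q$. Since $b\ne-b$,
the integer $d_b$ is even, and hence $\gamma(-b)^2=Q$. Therefore
$\tau_b=\pm1$. As $p$ is odd, (2) gives $\tau_b=1$.
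\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{formula}]
The BSD conjecture holds by Lemma \ref{bsd}. The formula for the rank
then follows from Proposition \ref{L} and Corollary \ref{tau}(1).
The two properties of $\tau_b$ follow from Corollary \ref{tau}(3)
and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for odd $q$]
We take $P$ and $N$ as in \eqref{choice}, and choose $c$ and $V=V_m$
by Lemma \ref{orbits} as follows.
\begin{itemize}
\item If $r=0$, let $c$ be a non-square, and let $m$ be odd and prime
to $p$.
\item If $p\nmid r$, let $c$ be a non-square, and let $m$ be even with
$|\mathcal O_{V_m}|=r$.
\item If $r>0$ and $p\mid r$, let $c=1$, and let $m$ be even with
$|\mathcal O_{V_m}|=r-1$.
\end{itemize}
In each case, Theorem \ref{formula} gives (1) and (3), and Proposition
\ref{end} gives (2).

There are infinitely many choices of $m$, and $\deg A=p^k>m$.
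The set of points of $\mathbb P^1(\F)$ at which $J_V$ does not have
potentially good reduction is finite, and depends only on the
$\overline K$-isogeny class of $J_V$. By Proposition \ref{end}, it
contains the $p^k$ roots of $A$. Hence infinitely many isogeny classes
occur.
\end{proof}

\begin{example}
If $q=p$, we can take for $\sum_i\beta_iT^i$ the minimal polynomial
over $\F_p$ of an element of order $m$. Let $q=3$. For $m=2$, $4$ and
$16$, we take $T+1$, $T^2+1$ and $T^4+T^2-1$. For every $g$, $P$ and
$N$, the rank of $J_V(\F_3(t))$ is as follows.
\[
\begin{array}{c|ccc}
A(t)&t^3+t&t^9+t&-t^{81}+t^9+t\\ \hline
c=-1&1&2&5\\
c=1&2&3&6
\end{array}
\]
\end{example}

\begin{corollary}\label{higher}
Let $M$ be a finitely generated field of transcendence degree at least
two over its field of constants $\F_q$. Assume that $q$ is odd or a
square. For all $g\ge1$ and $r\ge0$, there are infinitely many
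Jacobians $J$ of dimension $g$ over $M$, pairwise non-isogenous over
$\overline M$, such that $\End(J_{\overline M})=\Z$ and
$\rank J(M)=r$.
\end{corollary}
\begin{proof}
Let $Y$ be a normal projective model of $M$. By the Bertini theorems
over finite fields (\cite{Po}, \cite{CP}), $Y$ has a hypersurface
section which is geometrically irreducible and generically smooth.
It is the divisor of zeros of some $t\in M$.

Let $\Gamma$ be the smooth projective curve whose function field is
the algebraic closure of $K=\F_q(t)$ in $M$. Each point of
$\Gamma(\F)$ is the only pole of a non-constant function on
$\Gamma_\F$, and hence lies under a prime divisor of $Y_\F$. Thus $t$
has only one zero on $\Gamma_\F$, and it is simple. Hence $K$ is
algebraically closed in $M$. Since $t$ is not a $p$-th power in $M$,
we have $M=K(W)$ for a geometrically integral variety $W$ over $K$.

Only finitely many of the Jacobians $J$ in Theorem \ref{main} are
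isogeny factors over $\overline K$ of the Albanese variety of
$W_{\overline K}$. For the others, every rational map from $W$ to $J$
is constant, and so $J(M)=J(K)$. Homomorphisms between abelian
varieties over $\overline K$ do not change on passing to
$\overline M$.
\end{proof}

\begin{appendices}
\section{The case of characteristic two}\label{two}

We prove Theorem \ref{main} for $p=2$ and $q=q_0^2$. Let $\ell$ be an
odd prime. For $a\in\{0,1\}$ and $c\in\F_q$, let
\[
h(x):=(x+a)^{-(2g-1)}+c.
\]
In this appendix, $J_V$ denotes the Jacobian of the curve of genus $g$
defined by
\begin{equation}\label{curve2}
y^2+y=A(t)x+h(x).
\end{equation}

For $V=\{0\}$, we write $u$ for $t$. The first cohomology group of
\eqref{curve2} is then the generic stalk of the Fourier transform
$\mathcal H$ of the Artin--Schreier sheaf $\mathcal L_\psi(h)$.
We use the following consequences of Laumon's theory
(\cite{La}, \cite[\S\S7.3--7.5]{K1}).
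\begin{itemize}
\item[{\rm(a)}] The sheaf $\mathcal H$ is a geometrically irreducible
middle extension on $\mathbb A^1$, lisse on $\mathbb G_{\rm m}$.
Its trace at $u\in\F_Q$ is $-\sum_{x\ne a}\psi_Q(ux+h(x))$.
\item[{\rm(b)}] Its local monodromy at $0$ is a non-trivial unipotent
pseudo-reflection.
\item[{\rm(c)}] All the slopes of $\mathcal H\otimes\mathcal L_\psi(au)$
at $\infty$ are equal to $(2g-1)/(2g)$.
\end{itemize}

\begin{lemma}\label{end2}
We have $\End(J_{V,\overline K})=\Z$, and $J_V$ does not have
potentially good reduction at any root of $A$.
\end{lemma}
\begin{proof}
We may assume that $V=\{0\}$. The second assertion follows from (b).
The space $E:=\End(J_{V,\overline K})\otimes\overline\Q_\ell$ is a
subrepresentation of $\End(\mathcal H)$ with finite monodromy. By (a)
and (b), it is lisse on $\mathbb A^1_\F$. By (c), its slopes at
$\infty$ are less than one. By the Grothendieck--Ogg--Shafarevich
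formula, the Swan conductor of a non-trivial irreducible lisse sheaf
on $\mathbb A^1_\F$ is at least its rank. Hence $E$ is geometrically
trivial. By (a) and Schur's lemma, $\dim E=1$.
\end{proof}

\begin{proposition}\label{L2}
The Jacobian $J_V$ satisfies the BSD conjecture, and
\[
L(J_V,T)=\prod_b\Bigl(1-\psi_{q^{d_b}}(h(b))\,(qT)^{d_b}\Bigr),
\]
where $b$ runs through representatives of the $\sigma$-orbits in
$V\setminus\{a\}$.
\end{proposition}
\begin{proof}
As in the proof of Lemma \ref{count}, we have
$A(t)x=B(x)t^{2^k}+z^2+z$ for some $z\in\F_q[x,t]$. Hence the surface
\eqref{curve2} is isomorphic to $y^2+y=B(x)t^{2^k}+h(x)$. Its function
field is purely inseparable over $\F_q(x,y)$, and so the surface is
dominated by a plane. Thus Theorem \ref{dpc} applies.

Over $\F$, we have
$A_*A^*\mathcal H\simeq\bigoplus_{b\in V}
\mathcal H\otimes\mathcal L_\psi(bu)$.
By (c), all the slopes of this sheaf at $\infty$ are positive. Hence
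the Euler factor of $J_V$ at $\infty$ is trivial. Since $A$ is
\'etale, (a) and Lemma \ref{count} show that the sum of the Frobenius
traces at the points of $\F_Q$ is
\[
-\sum_{b\in V\cap\F_Q}\ \sum_{u\in\F_Q}\ \sum_{x\ne a}
\psi_Q(bu+ux+h(x))
=-Q\sum_{b\in V\cap\F_Q,\ b\ne a}\psi_Q(h(b)).
\]
This gives the formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for even $q$]
Let $s\ge1$ be odd. We apply Lemma \ref{orbits} over $\F_{q_0}$, and
take $V=V_m$ with $m>1$ such that $x\mapsto x^{q_0}$ has $s$ orbits in
$V\setminus\{0\}$. Then $1\notin V$. Since $m$ is odd, these orbits
are also the $\sigma$-orbits, and $[\F_q(b):\F_{q_0}(b)]=2$ for every
$b\in V$. Hence $(b+a)^{-(2g-1)}\in\F_q(b)$ has trace zero for
$b\ne a$, and
\[
\psi_{q^{d_b}}(h(b))=\psi_q(c)^{d_b}=\psi_q(c).
\]
By Proposition \ref{L2}, we obtain
\[
\rank J_V(K)=
\begin{cases}
0&\text{if $\psi_q(c)=-1$},\\
s&\text{if $c=0$ and $a=0$},\\
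s+1&\text{if $c=0$ and $a=1$}.
\end{cases}
\]
Thus every $r\ge0$ occurs, with $m$ arbitrarily large. Proposition
\ref{L2} gives (3). Lemma \ref{end2} gives (2), and shows as in the
case of odd $q$ that infinitely many $\overline K$-isogeny classes
occur.
\end{proof}
\end{appendices}

\begin{thebibliography}{99}
\bibitem{Be} L.~Berger, Towers of surfaces dominated by products of
curves and elliptic curves of large rank over function fields,
J. Number Theory 128 (2008).
\bibitem{Bo} E.~Bombieri, On exponential sums in finite fields,
Amer. J. Math. 88 (1966).
\bibitem{BLR} S.~Bosch, W.~L\"utkebohmert and M.~Raynaud,
\emph{N\'eron models}, Springer, 1990.
\bibitem{CP} F.~Charles and B.~Poonen, Bertini irreducibility theorems
over finite fields, J. Amer. Math. Soc. 29 (2016).
\bibitem{CIMP} L.~Chen, J.~Im, S.~J.~Miller and D.~Pradhan, On the
existence of hyperelliptic curves over $\Q(T)$ with certain Jacobian
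ranks, arXiv:2608.13623.
\bibitem{GP} S.~Gajovi\'c and S.~W.~Park, Infinitely many
hyperelliptic curves of small genus and small fixed rank, and of any
genus and rank two, arXiv:2505.22470.
\bibitem{G1} R.~Griffon, Bounds on special values of $L$-functions of
elliptic curves in an Artin--Schreier family, arXiv:1801.08492.
\bibitem{G2} R.~Griffon, A new family of elliptic curves with
unbounded rank, arXiv:1809.07755.
\bibitem{KT} K.~Kato and F.~Trihan, On the conjectures of Birch and
Swinnerton-Dyer in characteristic $p>0$, Invent. Math. 153 (2003).
\bibitem{K1} N.~M.~Katz, \emph{Exponential sums and differential
equations}, Ann. of Math. Studies 124, 1990.
\bibitem{K2} N.~M.~Katz, \emph{Rigid local systems},
Ann. of Math. Studies 139, 1996.
\bibitem{KP} P.~Koymans and C.~Pagano, Elliptic curves of rank one
over number fields, arXiv:2505.16910.
\bibitem{La} G.~Laumon, Transformation de Fourier, constantes
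d'\'equations fonctionnelles et conjecture de Weil,
Publ. Math. IH\'ES 65 (1987).
\bibitem{Po} B.~Poonen, Bertini theorems over finite fields,
Ann. of Math. 160 (2004).
\bibitem{PU} R.~Pries and D.~Ulmer, Arithmetic of abelian varieties in
Artin--Schreier extensions, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{TT} D.~Takeuchi and T.~Tsushima, Gauss sums and
Van der Geer--Van der Vlugt curves, Bull. Lond. Math. Soc. 56 (2024).
\bibitem{TS} J.~Tate and I.~R.~Shafarevich, The rank of elliptic
curves, Dokl. Akad. Nauk SSSR 175 (1967).
\bibitem{U1} D.~Ulmer, Elliptic curves with large rank over function
fields, Ann. of Math. 155 (2002).
\bibitem{U2} D.~Ulmer, $L$-functions with large analytic rank and
abelian varieties with large algebraic rank over function fields,
Invent. Math. 167 (2007).
\bibitem{U3} D.~Ulmer, CRM lectures on curves and Jacobians over
function fields, arXiv:1203.5573.
\bibitem{Zy} D.~Zywina, On the infinitude of elliptic curves over a
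number field with prescribed small rank, arXiv:2602.10865.
\end{thebibliography}
\end{document}
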